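\documentclass{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gal}{\textrm{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}

\title{The Integral Hasse Principle for Sums of Two Norms from Arbitrary Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the integral Hasse principle for a sum of two norm forms of arbitrary degrees. An indefinite sum represents every non-zero integer that it represents locally. A definite sum represents every large integer that has sufficiently non-singular local representations. In particular, we prove a conjecture of Iwaniec and Pomyka\l a on sums and differences of norms. The proof combines a spectral bound for a divisibility graph with the recent zero-free half-plane for Hecke $L$-functions.
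\end{abstract}

\section{Introduction and Statement of Results}

By a \emph{norm form} we mean a form with integer coefficients of the shape
$$
F(x)=c\,N_{K/\Q}(x_1\alpha_1+\cdots+x_d\alpha_d),
$$
where $c\in\Q^*$ and $\alpha_1,\ldots,\alpha_d$ is a basis of a number field $K$. In 1962 Birch, Davenport and Lewis (\cite{BDL}) found that the circle method applies to a sum of two such forms as soon as one further variable is present. Their argument gives the following.

\begin{thm}[Birch, Davenport and Lewis]\label{BDLThm}
Let $F_1,F_2$ be norm forms of degree $d$. If $F_1(x)+F_2(y)=z^d$ has a non-singular solution over $\R$ and over every $\Q_p$, then it has a non-trivial solution in integers.
\end{thm}

Without the extra variable we arrive at the binary additive problem
\begin{equation}\label{mainEqn}
F_1(x)+F_2(y)=n.
\end{equation}
For two quadratic fields this is a question about quaternary quadratic forms, going back to Kloosterman (\cite{Kl}). Linnik's dispersion method (\cite{Li}) reaches certain cases in which one field is quadratic. Iwaniec and Pomyka\l a (\cite{IP}) studied ideal norms from quartic fields, and conjectured that for any abelian field the evident local conditions suffice.

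Several papers treat related equations with more free variables. Heath-Brown and Skorobogatov (\cite{HBS}) used the method of \cite{BDL} to find rational points on $N_{K/\Q}(z)=c(t-e_1)(t-e_2)$. Browning and Matthiesen (\cite{BM}) allowed any number of linear factors. Derenthal and Wei (\cite{DW}) obtained integral points when the factors involve at least two variables, and left the case of one variable open. Kane (\cite{Ka}) solved linear equations in three or more primes from Chebotarev classes. Among binary problems, there has been recent progress on smooth shifted primes (OpenAI, \cite{O1,O2}), on the M\"obius function at shifted primes (L\"u, Wang and Wu, \cite{LWW}), and on shifted convolutions of divisor functions (Walsh, \cite{Wa}). These last papers are the closest to ours in method.

Here we solve Equation \eqref{mainEqn} with no restriction on the two fields or on their degrees.

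\begin{thm}\label{mainThm}
Let $F_1,F_2$ be norm forms and let $\Phi(x,y)=F_1(x)+F_2(y)$.
\begin{enumerate}
\item[(a)] Suppose that $\Phi$ is indefinite and $n\neq0$. If $\Phi=n$ is soluble in $\Z_p$ for every $p$, then it has infinitely many integer solutions. These are dense in the product over all $p$ of the sets of $\Z_p$-solutions.
\item[(b)] Suppose that $\Phi$ takes no negative values. Let $\Delta$ be a positive integer and let $n$ be sufficiently large in terms of $\Phi$ and $\Delta$. Suppose that for every $p$ the equation $\Phi=n$ has a solution in $\Z_p$ at which the greatest common divisor of the partial derivatives of $\Phi$ divides $\Delta$. Then it has at least $n(\log n)^{-3}$ integer solutions.
\end{enumerate}
\end{thm}

Some condition on the derivatives is needed in (b), since $x^2+y^2+7z^2+7w^2$ represents every $3\cdot7^m$ locally and none of them globally. The proof uses the condition only at finitely many primes depending on $\Phi$. By Euler's identity it may therefore be omitted for squarefree $n$. As an example, if $\ell$ is an odd prime, then every large $n\equiv1$ or $2\pmod\ell$ is a sum of two norms from $\Z[\zeta_\ell]$.

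We deduce Theorem \ref{mainThm} from a statement about primes. A \emph{Chebotarev set} for a Galois extension $E/\Q$ is the set of unramified primes with a given Frobenius class.

\begin{thm}\label{ChebThm}
Let $E/\Q$ be a finite Galois extension with maximal abelian subextension $\Q(\zeta_M)$, where $M$ is even. Let $\mc Q_1,\mc Q_2$ be Chebotarev sets for $E$, and let $r_1,r_2\in(\Z/M\Z)^*$ be the images of their Frobenius classes. Let $\mc M_i$ consist of the integers coprime to $M$ that are the product of a prime of $\mc Q_i$ and of primes splitting completely in $E$. Let $A,B$ be coprime non-zero integers whose prime factors divide $M$, and let $n\equiv Ar_1+Br_2\pmod M$ be non-zero. Then
$$
Am_1+Bm_2=n,\qquad m_1\in\mc M_1,\quad m_2\in\mc M_2,
$$
has infinitely many solutions if $AB<0$. It has at least $n(\log n)^{-5/2}$ solutions if $A,B>0$ and $n$ is sufficiently large.
\end{thm}

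The cyclotomic case gives the conjecture of \cite{IP}.

\begin{cor}\label{IPCor}
Let $K$ be an abelian field of conductor $f$, corresponding to a subgroup $\mc H$ of $(\Z/f\Z)^*$. Suppose that $n>0$ is congruent modulo $f$ to $\alpha\pm\beta$ with $\alpha,\beta\in\mc H$, and that $n$ is even unless $2$ splits completely in $K$. Consider $n=m_1\pm m_2$, where $m_1,m_2$ are products of completely split primes. For the minus sign there are infinitely many solutions. For the plus sign the number of solutions tends to infinity with $n$.
\end{cor}

Apart from classical results, we quote one theorem. It extends the quasi-Riemann hypothesis of \cite{O3} to all number fields, and appears in the recent preprints of Cureton and Thorner (\cite{CT}) and, with a better constant, of Liu (\cite{Liu}).

\begin{thm}[Cureton and Thorner; Liu]\label{QRHThm}
The $L$-function of a finite order Hecke character of any number field has no zero with $\Re(s)>31/32$.
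\end{thm}

The value $31/32$ is unimportant, but some information of this kind seems necessary. If $K$ is totally complex and $n\equiv3\pmod4$ is prime, then writing $n$ as a sum of two non-zero norms from $K$ produces a norm less than $n$ which is a quadratic non-residue modulo $n$. For fields of large degree, Burgess's bounds do not supply one.

\section{Overview}

\subsection{Earlier Methods}

The proof of Theorem \ref{BDLThm} bounds the generating functions of $F_1$ and $F_2$ in $L^2$ and takes all of its cancellation from $z^d$. It therefore says nothing about Equation \eqref{mainEqn}.

What can replace the third variable is that a norm remains a norm when multiplied by a small split prime. Invariance under small primes was applied to binary problems by Tao (\cite{Ta}). Helfgott and Radziwi\l\l\ (\cite{HR}) and Pilatte (\cite{Pi}) recast it as a question about eigenvalues of divisibility graphs. Norms have density zero, so we need to save several powers of $\log n$, as the graphs of \cite{O1,O2} do.

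We take three ideas from \cite{O1,O2}. The first is to use Cauchy--Schwarz to make the shift a difference of small factors. The second is to multiply both variables by many further small primes. The third is to compare the resulting graph with an ideal operator in which the divisibility conditions are averaged out.

\subsection{Outline of Our Proof}

We look for solutions of $Acp+Baw=n$. Here $p\in\mc Q_1$ and $w\in\mc Q_2$ are large primes, $c$ is a small split prime, and $a$ is a product of $2000$ small split primes. In Section \ref{prelimSec} we write the weight on $w$ as a local approximation plus an error. The main task is a variance bound for the error, Theorem \ref{VarThm}, which has a major arc part and a minor arc part.

Section \ref{majorSec} treats the major arcs. Characters to a modulus of size about $n$ appear, and Theorem \ref{QRHThm} makes the sum over $c$ small for nearly all of them.

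Section \ref{minorSec} treats the minor arcs, uniformly in $n$. It uses no result of \cite{O1,O2}, and it makes the comparison with the ideal operator in a different way. We regard the residues of a vertex modulo the small primes as independent random variables. In Section \ref{inflSec} we show that the graph acts like the ideal operator on vectors that depend only mildly on these variables. In Section \ref{momentSec} we show that the columns of a high power of the adjacency matrix are such vectors. This bounds the moments of the matrix without any classification of closed walks.

Sections \ref{ChebSec} and \ref{mainSec} contain the proofs of Theorems \ref{ChebThm} and \ref{mainThm}. Section \ref{appSec} applies them to integral points on $N_{K/\Q}(z)=c(t-e_1)(t-e_2)$.

\section{Preliminaries}\label{prelimSec}

\subsection{Notation and Parameters}

Until the end of Section \ref{ChebSec} we keep the data of Theorem \ref{ChebThm}. Changing all signs if necessary, we assume $B>0$. If $A>0$ we put $X=n$. If $A<0$ we fix $n$ and let $X$ be a large parameter. Implied constants may depend on $E,M,A,B$, and $X$ is always sufficiently large. An estimate containing the letter $J$ is asserted for every fixed $J>0$, with a constant that also depends on $J$. We write $e(\theta)=e^{2\pi i\theta}$, and $\|\cdot\|$ is the $L^2$ norm of a function or the operator norm of a matrix.

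Set
\begin{gather*}
L=\log X,\qquad H=\lfloor\exp((\log L)^2)\rfloor,\qquad Q=L^{12},\qquad j=2000,\\
k=\lfloor L^{1/10}\rfloor,\qquad R=\lfloor L^{1/5}\rfloor,\qquad Y=(2H)^{jk+3}.
\end{gather*}
Thus $H$ exceeds every fixed power of $L$, while $\log H=L^{o(1)}$ and $\log Y=o(R)$.

\begin{defn}
Divide $(H,3H/2]$ into $j+1$ equal intervals. Let $\mc P_0,\ldots,\mc P_j$ be the sets of primes in these intervals that split completely in $E$ and do not divide $n$. Let $\mc P$ be their union and $P$ the product of its elements. Let $\mc A$ be the set of products $p_1\cdots p_j$ with $p_i\in\mc P_i$.
\end{defn}

We have $|\mc P_i|\asymp H/\log H$ and $\sum_{p\in\mc P}1/p\leq1$. Through Section \ref{ChebSec}, the letters $c,c'$ denote elements of $\mc P_0$, and $a,b$ denote elements of $\mc A$.

\subsection{Primes in Chebotarev Sets}

\begin{lem}\label{PrimeLem}
Let $\mc Q$ be a Chebotarev set for $E$, with density $\delta$ and residue $r$ modulo $M$. Let $\chi$ be a character modulo $q$, induced by the primitive character $\chi^*$. For $y\geq2$ and real $\tau$,
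$$
\sum_{\substack{p\leq y\\p\in\mc Q}}\chi(p)p^{-i\tau}\log p=\epsilon_\chi\frac{\delta y^{1-i\tau}}{1-i\tau}+O\left(y^{49/50}\log^2(qy(|\tau|+2))\right),
$$
where $\epsilon_\chi=\chi^*(r)$ if the conductor of $\chi$ divides $M$, and $\epsilon_\chi=0$ otherwise. In particular, if $M|q$ and $(r',q)=1$, then
\begin{equation}\label{APEqn}
\sum_{\substack{p\leq y,\ p\in\mc Q\\p\equiv r'\ (q)}}\log p=\one_{r'\equiv r\ (M)}\frac{\delta\phi(M)y}{\phi(q)}+O\left(y^{49/50}\log^2(qy)\right).
\end{equation}
\end{lem}
\begin{proof}
Let $\sigma$ lie in the Frobenius class and let $E^\sigma$ be its fixed field. We use Deuring's reduction in the form given in \cite[Section 3.3]{Ka}. Up to an acceptable error, it expresses our sum as
$$
\delta\sum_\xi\overline{\xi}(\sigma)\sum_{N\mf a\leq y}\Lambda(\mf a)\xi(\mf a)\chi(N\mf a)(N\mf a)^{-i\tau},
$$
where $\xi$ runs over the characters of $\Gal(E/E^\sigma)$ and $\mf a$ over ideals of $E^\sigma$.

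By Theorem \ref{QRHThm}, the logarithmic derivative of $L(s,\xi\cdot\chi\circ N)$ is $O(\log(q(|s|+2)))$ for $\Re(s)\geq49/50$, away from a possible pole at $s=1$. Perron's formula, truncated at height about $y$, gives the error term.

A pole occurs when $\chi$, as a Galois character, restricts to $\overline\xi$ over $E^\sigma$. This forces $\chi$ to factor through $\Gal(E/\Q)$, and hence through $(\Z/M\Z)^*$. In that case exactly one $\xi$ gives a pole, and it has $\overline\xi(\sigma)=\chi^*(r)$. Equation \eqref{APEqn} follows by orthogonality.
\end{proof}

\subsection{Arcs and Exponential Sums}

\begin{defn}
Let $\mf M\subset\R/\Z$ be the set of points within $Q/H$ of a reduced fraction $\rho/q$ with $q\leq Q$. Fix an even smooth function $\psi_0:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\psi(\theta)$ be the sum of $\psi_0((\theta-\rho/q)H/Q)$ over all such fractions. For $h\in\Z$ put
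$$
\kappa(h)=\int_0^1\psi(\theta)e(\theta h)d\theta,\qquad\nu(h)=\one_{h=0}-\kappa(h).
$$
\end{defn}

The summands of $\psi$ have disjoint supports, so $0\leq\psi\leq1$, with $\psi=1$ on $\mf M$. The functions $\kappa$ and $\nu$ are real and even, and
\begin{equation}\label{kernelEqn}
\kappa(h)\ll\frac{Q^3}{H}\left(1+\frac{Q|h|}{H}\right)^{-J},\qquad|\nu(h)|\leq1,\qquad\sum_h|\nu(h)|\ll Q^2.
\end{equation}

\begin{lem}\label{BilinearLem}
For all real $\alpha$ and $\gamma$,
$$
\sum_{\substack{p\in\mc P\\\alpha p\notin\mf M}}\frac1p\left|\sum_c\frac{e((\alpha p+\gamma)c)}{c}\right|\ll L^{-6}\log^2H.
$$
\end{lem}
\begin{proof}
Choose a reduced fraction with $q\leq2H^2/Q$ and $|\alpha-\rho/q|\leq Q/(2qH^2)$. If $q\leq Q$, then $\alpha p\in\mf M$ for every $p\in\mc P$ and the sum is empty. Otherwise Vinogradov's bilinear estimate (\cite[Chapter 13]{IK}) bounds it by
$$
O\left((q^{-1}+H^{-1}+qH^{-2})^{1/2}\log^2H\right)=O(Q^{-1/2}\log^2H).\qedhere
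$$
\end{proof}

The next lemma combines Gallagher's lemma (\cite[Lemma 1]{Ga}) with an averaging device of Saffari and Vaughan (\cite{SV}).

\begin{lem}\label{MellinLem}
Let $z_x$ be complex numbers supported on positive integers $x\asymp Z$. For $T\geq1$,
$$
\int_{|\gamma|\leq T/Z}\Big|\sum_xz_xe(\gamma x)\Big|^2d\gamma\ll\frac1Z\int_\R\Big|\sum_xz_xx^{-i\tau}\Big|^2\frac{d\tau}{(1+|\tau|/T)^2}.
$$
\end{lem}
\begin{proof}
Let $U(y)=\sum_{x\leq y}z_x$, and let $h$ be a small constant times $Z/T$. Gallagher's lemma bounds the left side by $O(h^{-2}\int|U(y+h)-U(y)|^2dy)$. Compare both values with $U(y+v)$ and average over $2h\leq v\leq3h$. This gives the bound
$$
O\left(h^{-3}\int_{y\asymp Z}\int_0^{3h}|U(y+v)-U(y)|^2dv\,dy\right).
$$
On writing $y+v=ye^\eta$, this is
$$
\ll\frac{Z}{h^2}\max_{0\leq\eta\ll1/T}\int_0^\infty|U(ye^\eta)-U(y)|^2\frac{dy}y.
$$
By Plancherel's theorem, the last integral is $\ll\int|\sum z_xx^{-i\tau}|^2\min(T^{-2},\tau^{-2})d\tau$.
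\end{proof}

\subsection{Local Approximations}

Let $W=X/(4B(2H)^j)$, let $\Pi$ be the product of all primes up to $2H$, and let $\delta_i$ be the density of $\mc Q_i$. We approximate $\mc Q_2$ by a sifted progression, as in \cite[Section 3.4]{Ka}.

\begin{defn}
For integers $W<w\leq2W$ coprime to $n\Pi$, put
$$
g(w)=\one_{w\in\mc Q_2}\log w,\qquad g^\sharp(w)=\delta_2\phi(M)\frac{\Pi}{\phi(\Pi)}\one_{w\equiv r_2\ (M)},\qquad g^\flat=g-g^\sharp.
$$
All three functions vanish elsewhere. Put $G(v)=g(w)$ if $v=Baw$ with $a\in\mc A$ and $w$ as above, and $G(v)=0$ otherwise. Define $G^\sharp$ and $G^\flat$ in the same way.
\end{defn}

The representation $v=Baw$ is unique. All of these functions are $O(L)$. On the supports of $G,G^\sharp,G^\flat$ we have $v\asymp X$ and $(n-v)/A\asymp X$, both quantities being positive. In particular $v\neq n$ there. We also have
\begin{equation}\label{normEqn}
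\|G^\flat\|^2\leq H^j\|g^\flat\|^2\ll XL^2.
\end{equation}

\begin{lem}\label{FlatLem}
For $q\leq Q$, the sum of $g^\flat$ over the part of any interval lying in any residue class modulo $Mq$ is $O(WL^{-J})$.
\end{lem}
\begin{proof}
We may take a reduced class $r'$ and an interval $I\subset(W,2W]$. At most $L$ primes above $2H$ divide $n$, so ignoring coprimality to them costs $O(WL^2/H)$. Apply Equation \eqref{APEqn} to $g$, and the fundamental lemma of the sieve (\cite[Chapter 6]{IK}) to $g^\sharp$. Both sums equal $\one_{r'\equiv r_2\ (M)}\delta_2\phi(M)|I|/\phi(Mq)+O(WL^{-J})$.
\end{proof}

Sections \ref{majorSec} and \ref{minorSec} are devoted to the following bound.

\begin{thm}\label{VarThm}
We have
$$
\sum_{m\in\Z}\Big|\sum_cG^\flat(n-cm)\Big|^2\ll XHL^{-3}.
$$
\end{thm}

Expanding the square leads to the case $h=0$ of the following sums.

\begin{defn}
For $h\in\Z$, let $C(h)$ be the sum of $G^\flat(v)G^\flat(v')$ over all $c,c',v,v'$ with
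$$
c'v'-cv=tn,\qquad\text{where }t=h+c'-c.
$$
Let $C^*(h)$ be the part of this sum with $0<|t|<H$. Put $G_1(x)=\sum_{cv=x}G^\flat(v)$.
\end{defn}

The sum defining $G_1(x)$ has at most one non-zero term. Hence $\|G_1\|^2\ll XHL^2$.

\section{The Major Arcs}\label{majorSec}

\begin{prop}\label{MajorProp}
We have $\sum_h\kappa(h)C^*(h)\ll XHL^{-J}$.
\end{prop}
\begin{proof}
For each $t$ we have $\sum_x|G_1(x)G_1(x+tn)|\leq\|G_1\|^2$. If $|t|\geq H$, then $|h|\geq|t|/2$. So by Equation \eqref{kernelEqn} the terms with $t=0$ or $|t|\geq H$ are negligible, and we may replace $C^*$ by $C$.

The equation defining $C(h)$ reads $c'(v'-n)-c(v-n)=hn$. Therefore
$$
\sum_h\kappa(h)C(h)=\int_0^1\psi(\theta)\sum_{x_0\bmod n}\Big|\sum_{cv\equiv x_0\ (n)}G^\flat(v)e(\theta cv/n)e(-\theta c)\Big|^2d\theta.
$$
We can afford to lose any fixed power of $L$. It is thus enough to treat a single arc $\theta=\rho/q+\beta$ with $|\beta|\leq2Q/H$.

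Write $v=Baw$. By Cauchy--Schwarz we may fix $c\equiv c_0\pmod q$, and refine the classes $x_0$ into classes of $caw$ modulo $q|n|$. The phases involving $\rho/q$ are then constant. We remove $e(-\beta c)$ by partial summation, at the cost of a factor $O(Q^2)$ and a condition $c>y$ with $y$ fixed. The remaining phase is $e(\beta Bcaw/n)$.

Apply Lemma \ref{MellinLem} with $Z=XH$ and $T=2BQX/|n|$. Since $caw$ is coprime to $qn$, we may then pass to characters modulo $q|n|$. As $|n|/\phi(q|n|)\ll L$, it suffices to prove that
\begin{equation}\label{charEqn}
\sum_{\chi\bmod q|n|}\int_\R|D_1(\chi,\tau)D_2(\chi,\tau)|^2\frac{d\tau}{(1+|\tau|/T)^2}\ll X^2H^2L^{-J},
\end{equation}
where
$$
D_1=\sum_{\substack{c>y\\c\equiv c_0\ (q)}}\chi(c)c^{-i\tau},\qquad D_2=\sum_{a,w}g^\flat(w)\chi(aw)(aw)^{-i\tau}.
$$

The hybrid mean value theorem (\cite[Theorem 6.4]{Mo}) and Equation \eqref{normEqn} give, for $U\geq1$,
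$$
\sum_\chi\int_{|\tau|\leq U}|D_2|^2d\tau\ll(q|n|U+X)XL^2.
$$
Hence the range $|\tau|>X^2$ contributes $O(XH^2Q^3L^2)$ to Equation \eqref{charEqn}. Likewise, the pairs $(\chi,\tau)$ with $D_1\ll HL^{-J-13}$ contribute $O(X^2H^2L^{-2J})$.

Detect the condition $c\equiv c_0\pmod q$ by characters and apply Lemma \ref{PrimeLem}. For $|\tau|\leq X^2$, this shows that $D_1\ll HL^{-J-13}$ unless the conductor of $\chi$ divides $Mq$ and $|\tau|\leq L^{J+13}$. There are at most $Mq$ such characters. On the support of $g^\flat$, each of them depends only on $w$ modulo $Mq$. For these pairs, Lemma \ref{FlatLem} and partial summation show that $D_2$ is smaller than $X$ by any fixed power of $L$. This proves Equation \eqref{charEqn}.
\end{proof}

\section{The Minor Arcs}\label{minorSec}

Our goal is the following estimate. Its proof uses only the size and the support of $g^\flat$.

\begin{prop}\label{MinorProp}
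We have $\sum_h\nu(h)C^*(h)\ll XHL^{-3}$.
\end{prop}

\subsection{The Graph}

\begin{defn}
Let $\mc D$ be the set of divisors of $P$ having no prime factor in $\mc P_0$ and exactly $k-1$ in each of $\mc P_1,\ldots,\mc P_j$. A squarefree number $s=dac$ with $d\in\mc D$ has exactly $k^j$ divisors in $\mc A$. Let $\mc S$ be the set of such $s$ for which no reduced residue class modulo a prime of $\mc P$ contains more than $3^j$ of these divisors.
\end{defn}

\begin{lem}\label{GoodLem}
For any $a$ and $c$, the proportion of $d\in\mc D$ with $dac\notin\mc S$ is $O(H^{-1/2})$.
\end{lem}
\begin{proof}
Choose the $j(k-1)$ prime factors of $d$ independently and uniformly from their sets $\mc P_i$. They are distinct and prime to $a$, except with probability $H^{-1+o(1)}$.

Suppose that a reduced class modulo $p\in\mc P$ contains more than $3^j$ of the divisors. Then it contains $a_1,a_2,a_3$ such that $a_2$ has a prime factor not dividing $aa_1$, and $a_3$ has a prime factor not dividing $aa_1a_2$. Both of these factors are among the random primes.

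Fix $p$ and the positions of the factors of $a_1,a_2,a_3$, which can be done in $O(Hk^{3j})$ ways. Reveal the two special primes last, in order. The congruences $a_2\equiv a_1$ and $a_3\equiv a_1$ determine each of them modulo $p$, and hence uniquely. The total probability is $O(Hk^{3j}H^{-2}\log^2H)=O(H^{-1/2})$.
\end{proof}

Let $\Omega=\Z/P\Z=\prod_{p\in\mc P}\Z/p\Z$, with the uniform probability measure.

\begin{defn}
For $\omega\in\Omega$, define a matrix $\Gamma_\omega$ indexed by $1\leq\ell,\ell'\leq Y$ as follows. Suppose that
$$
(\omega+\ell,P)=dac\in\mc S,\qquad(\omega+\ell',P)=dbc'\in\mc S,\qquad\ell'-\ell=td,
$$
where $d\in\mc D$, $(ac,bc')=1$ and $0<|t|<H$. Then put
$$
\Gamma_\omega(\ell,\ell')=k^{-j}\nu(h),\qquad\text{where }t=h+c'-c.
$$
All other entries are zero.
\end{defn}

Here $d$ is the greatest common divisor of the two elements of $\mc S$, so the entry is well defined. The matrix is real and symmetric. Each row has at most $2Hk^j$ non-zero entries, so
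\begin{equation}\label{trivEqn}
\|\Gamma_\omega\|\leq\max_\ell\sum_{\ell'}|\Gamma_\omega(\ell,\ell')|\leq2H.
\end{equation}

\subsection{The Ideal Operator}

The cancellation on the minor arcs comes from the following lemma.

\begin{lem}\label{IdealLem}
Let $\theta$ be real, and let $z_s$ be complex numbers supported on the squarefree integers $s=dac$. Then
$$
k^{-j}\sum_{\substack{d\in\mc D\\\theta d\notin\mf M}}\frac1d\left|\sum_{a,c}\frac{z_{dac}\,e(\theta dc)}{ac}\right|^2\ll L^{-6}\log^2H\sum_s\frac{|z_s|^2}s.
$$
\end{lem}
\begin{proof}
Give $s$ the weight $1/s$, and give each $d$ with $\theta d\notin\mf M$ the weight $1/d$. The left side is $\|\mc Tz\|^2$ for an operator $\mc T$ between these weighted spaces, and
$$
(\mc T\mc T^*y)(d)=k^{-j}\sum_{(a,d)=1}\frac1a\sum_{\substack{b|da\\\theta d'\notin\mf M}}y(d')\sum_c\frac{e(\theta(d-d')c)}c,\qquad d'=\frac{da}b.
$$
This operator is self-adjoint, so its norm is at most its largest absolute row sum.

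Fix $d$ and write $a=p_1\cdots p_j$. A divisor $b$ is specified by choosing, for each $i$, either $p_i$ or one of the $k-1$ factors of $d$ in $\mc P_i$. There are $k^j$ such patterns. The pattern $b=a$ contributes at most $k^{-j}$.

In any other pattern, $b$ omits some $p_i$. Fix the other factors of $a$. Then $\theta d'=\alpha p_i$ with $\alpha$ independent of $p_i$, and Lemma \ref{BilinearLem} applies to the sum over $p_i$. So each such pattern contributes $O(k^{-j}L^{-6}\log^2H)$.
\end{proof}

\subsection{Functions of Small Influence}\label{inflSec}

For $m|P$, let $\E_m$ denote averaging over the coordinates of $\Omega$ at the primes dividing $m$.

\begin{defn}
A function $f:\Omega\to\C^Y$ is \emph{admissible} if $f(\omega)_\ell=0$ whenever $(\omega+\ell,P)\notin\mc S$. Put
$$
\|f\|^2=\E\sum_\ell|f(\omega)_\ell|^2,\qquad I(f)=\sum_{p\in\mc P}\|f-\E_pf\|^2,\qquad\|f\|_*^2=\|f\|^2+I(f).
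$$
\end{defn}

The quantity $I(f)$ is the total influence of $f$.

\begin{prop}\label{InflProp}
For admissible $f$ and $f'$,
$$
\E\langle f(\omega),\Gamma_\omega f'(\omega)\rangle\ll L^{-6}(\log H)^2\|f\|\|f'\|+Q^2k^{-j/2}\|f\|_*\|f'\|_*.
$$
\end{prop}
\begin{proof}
Regard $f$ as a function of $(x,\ell)\in\Omega\times\Z$, where $x=\omega+\ell$, extended by zero. This does not affect the operators $\E_p$. Write $\int$ for the average over $x$ and the sum over $\ell$.

For $s\in\mc S$, define $f_s(x,\ell)$ as follows. It is zero if some prime factor of $P/s$ divides $x$. Otherwise it is the value of $f$ obtained after setting the coordinates of $x$ at the primes dividing $s$ to zero. For $s\notin\mc S$ put $f_s=0$. Then $f_s$ does not depend on the coordinates dividing $s$, and
\begin{equation}\label{piecesEqn}
\sum_s\frac{\|f_s\|^2}s=\|f\|^2,\qquad\sum_s\frac1s\sum_{p\nmid s}\|f_s-\E_pf_s\|^2\leq I(f).
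\end{equation}
To see the inequality, fix $p$. For $p\nmid s$ the sets $\{(x,P/p)=s\}$ are disjoint, and are invariant under changes of the $p$ coordinate. On each of them $f=f_s$, because $sp\notin\mc S$.

The form that we wish to bound is
\begin{equation}\label{formEqn}
k^{-j}\sum_h\nu(h)\sum_{d,a,c,b,c'}\int\one_{\mc E}\,\overline{f_s(x,\ell)}\,f'_{s'}(x+td,\ell+td).
\end{equation}
Here $s=dac$ and $s'=dbc'$ lie in $\mc S$, $(ac,bc')=1$, $t=h+c'-c$ satisfies $0<|t|<H$, and $\mc E$ is the event that $(x,P)=s$ and $(x+td,P)=s'$.

\medskip\noindent\emph{Step 1: averaging over the primes at the other endpoint.} We claim that for each fixed $h$,
\begin{align}
k^{-j}\sum_{d,a,c,b,c'}\int\one_{\mc E}|\E_{bc'}f_s|^2&\leq\|f\|^2,\label{avgEqn}\\
k^{-j}\sum_{d,a,c,b,c'}\int\one_{\mc E}|f_s-\E_{bc'}f_s|^2&\ll k^{-j}I(f).\label{diffEqn}
\end{align}
The event $\mc E$ fixes $x$ modulo $sbc'$, and $\E_{bc'}f_s$ does not depend on those coordinates. So each integral in Equation \eqref{avgEqn} is at most $\|f_s\|^2/(sbc')$. Each $s$ arises from $k^j$ triples $(d,a,c)$, and Equation \eqref{avgEqn} follows.

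For Equation \eqref{diffEqn}, write $c'=p_0$ and $b=p_1\cdots p_j$ with $p_i\in\mc P_i$. By telescoping and Jensen's inequality,
$$
|f_s-\E_{bc'}f_s|^2\leq(j+1)\sum_{i=0}^j\E_{p_0\cdots p_{i-1}}|f_s-\E_{p_i}f_s|^2.
$$
Consider the $i$th term. The shift $td$ does not depend on $p_{i+1},\ldots,p_j$. So for given $x$, at most one choice of these primes makes $\mc E$ hold. Summing over them leaves at most the indicator that $s|x$ and $p_0\cdots p_i|x+td$. Integrating the coordinates dividing $sp_0\cdots p_{i-1}$, we obtain the bound
$$
k^{-j}\sum_s\sum_{p_0,\ldots,p_i}\frac1{sp_0\cdots p_{i-1}}\int|f_s-\E_{p_i}f_s|^2\cdot\#\left\{a|s:\ x+\frac{ts}{ac}\equiv0\ (p_i)\right\}.
$$
In this sum $p_i\nmid ts$. The congruence therefore places $a$ in at most one reduced class modulo $p_i$, and the count is at most $3^j$. We sum over $p_0,\ldots,p_{i-1}$ and use Equation \eqref{piecesEqn}. This proves Equation \eqref{diffEqn}.

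The same bounds hold for $f'$ with the endpoints exchanged. By Cauchy--Schwarz and Equation \eqref{kernelEqn}, we may replace $f_s$ by $\E_{bc'}f_s$ and $f'_{s'}$ by $\E_{ac}f'_{s'}$ in Equation \eqref{formEqn}. The error is $O(Q^2k^{-j/2}\|f\|_*\|f'\|_*)$.

\medskip\noindent\emph{Step 2: removing the divisibility conditions.} After this replacement, $\mc E$ may be relaxed to the conditions $s|x$ and $s'|x+td$. Indeed, the integrand vanishes if a prime of $\mc P$ not dividing $ss'$ divides $x$ or $x+td$. Moreover a prime factor of $acbc'$ cannot divide both, since it does not divide $td$.

The relaxed conditions fix $x$ modulo $dacbc'$, and neither factor depends on these coordinates. The operators $\E_m$ are self-adjoint and commute with translations, and $\E_{ac}f_s=f_s$ and $\E_{bc'}f'_{s'}=f'_{s'}$. Hence our form has become
\begin{equation}\label{idealEqn}
k^{-j}\sum_h\nu(h)\sum_{d,a,c,b,c'}\frac1{dacbc'}\int\overline{f_{dac}(x,\ell)}\,f'_{dbc'}(x+td,\ell+td).
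\end{equation}

We now drop the restrictions $(ac,bc')=1$ and $0<|t|<H$. For fixed $a,c$, the added triples $(b,c',h)$ satisfy $\sum|\nu(h)|/(bc')\ll L^{-J}$ by Equation \eqref{kernelEqn}. To check this, note that a common factor gives $O(Q^2/H)$, that $t=0$ with $c\neq c'$ gives $O(Q^3/H)$, and that $|t|\geq H$ forces $|h|\geq H/2$. The same holds with the endpoints exchanged. By Cauchy--Schwarz and Equation \eqref{piecesEqn}, the error is $O(L^{-J}\|f\|\|f'\|)$.

\medskip\noindent\emph{Step 3: Fourier analysis.} Apply Plancherel's theorem on $\Omega\times\Z$ to the unrestricted form \eqref{idealEqn}. Fix a character taking the value $e(\theta)$ at $(1,1)$, and let $z_s,z'_s$ be the transforms of $f_s,f'_s$ at this character. Its contribution is
$$
k^{-j}\sum_d\frac{1-\psi(\theta d)}d\;\overline{\sum_{a,c}\frac{z_{dac}\,e(\theta dc)}{ac}}\;\sum_{b,c'}\frac{z'_{dbc'}\,e(\theta dc')}{bc'}.
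$$
The function $1-\psi$ is bounded by $1$ and vanishes on $\mf M$. Apply Cauchy--Schwarz and Lemma \ref{IdealLem}, integrate over the characters, and use Equation \eqref{piecesEqn}. The result is $O(L^{-6}(\log H)^2\|f\|\|f'\|)$.
\end{proof}

\subsection{Moments}\label{momentSec}

Let $\omega^{(p)}$ be obtained from $\omega$ by resampling the $p$ coordinate, and let $\E'$ denote expectation over the new coordinate. Put
$$
\Xi_\omega=\sum_{p\in\mc P}\E'(\Gamma_\omega-\Gamma_{\omega^{(p)}})^2.
$$

\begin{lem}\label{XiLem}
We have $\|\Xi_\omega\|\ll Q^4L^2k$ outside a set of probability at most $e^{-L}$.
\end{lem}
\begin{proof}
Assume that no $\omega+m$ with $|m|\leq2Y$ is divisible by more than $L$ primes of $\mc P_0$. This fails with probability at most $(4Y+1)/\lfloor L\rfloor!\leq e^{-L}$.

Consider a row $\ell$ with $(\omega+\ell,P)=s\in\mc S$. The prime $c$ is determined by $s$, and there are $k^j$ choices of $d$. A non-zero entry $k^{-j}\nu(h)$ lies in a column $\ell'=\ell+(h+c'-c)d$, where
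\begin{equation}\label{auxEqn}
c'\ |\ \omega+\ell+(h-c)d.
\end{equation}
For given $d$ and $h$ there are at most $L$ such $c'$. So the absolute row sums of $\Gamma_\omega$ are $O(Q^2L)$. The same is true of each $\Gamma_{\omega^{(p)}}$.

Say that $p$ \emph{disturbs} $\ell$ if $(\omega+\ell,P)$ and $(\omega^{(p)}+\ell,P)$ differ and one of them lies in $\mc S$. This requires $(\omega+\ell,P)$ to have at most $jk+2$ prime factors. A prime not among them disturbs $\ell$ with probability at most $1/p$. Hence, for each $\ell$, these probabilities sum over $p$ to $O(k)$.

An entry $(\ell,\ell')$ changes only if $\ell$ or $\ell'$ is disturbed. We claim that
$$
\sum_p\E'\sum_{\ell'}|\Gamma_\omega(\ell,\ell')-\Gamma_{\omega^{(p)}}(\ell,\ell')|\ll Q^2Lk.
$$
The cases in which $\ell$ is disturbed contribute $O(k\cdot Q^2L)$. In the other cases $s$ is unchanged, and we fix $d$ and $h$. At most $L$ primes $c'$ satisfy Equation \eqref{auxEqn}, and each resulting column is disturbed with total probability $O(k)$. Any other $c'$ can occur only when $p=c'$, and then with probability at most $1/c'$. Multiplying by $k^{-j}|\nu(h)|$ and summing over $d$ and $h$ proves the claim.

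The claim and the row sum bound show that the symmetric matrix $\Xi_\omega$ has absolute row sums $O(Q^4L^2k)$.
\end{proof}

\begin{prop}\label{MomentProp}
We have $\E\tr\Gamma_\omega^{2R}\leq L^{-10R}$.
\end{prop}
\begin{proof}
Write $\E\tr\Gamma_\omega^{2R}=\lambda^{2R}$, and suppose that $\lambda>L^{-5}$. H\"older's inequality gives
\begin{equation}\label{HolderEqn}
\E\tr\Gamma_\omega^{2r}\leq Y^{1-r/R}\lambda^{2r}\leq2\lambda^{2r}\qquad(R-2\leq r\leq R).
\end{equation}

We use a mean value trace inequality, of the kind that underlies the matrix Efron--Stein inequalities of Paulin, Mackey and Tropp (\cite{PMT}). For real symmetric $U,V$ and $r\geq1$,
\begin{equation}\label{traceEqn}
\tr(U^r-V^r)^2\leq r^2\tr\left((U-V)^2(U^{2r-2}+V^{2r-2})\right).
\end{equation}
To prove it, take orthonormal eigenbases $u_i$ and $v_m$, with eigenvalues $\alpha_i$ and $\beta_m$. Multiply the scalar inequality
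$$
(\alpha_i^r-\beta_m^r)^2\leq r^2(\alpha_i-\beta_m)^2(\alpha_i^{2r-2}+\beta_m^{2r-2})
$$
by $\langle u_i,v_m\rangle^2$ and sum over $i$ and $m$.

Let $r$ be $R-1$ or $R$, and let $f_{r,m}(\omega)$ be the $m$th column of $\Gamma_\omega^r$. It is admissible. The pair $(\omega,\omega^{(p)})$ is exchangeable, so Equation \eqref{traceEqn} gives
$$
\sum_mI(f_{r,m})=\frac12\sum_p\E\,\E'\tr(\Gamma_\omega^r-\Gamma_{\omega^{(p)}}^r)^2\leq R^2\,\E\tr(\Xi_\omega\Gamma_\omega^{2r-2}).
$$
By Equation \eqref{trivEqn}, the exceptional set of Lemma \ref{XiLem} contributes at most $e^{-L}YH^{O(R)}\leq\lambda^{2r}$. By Equation \eqref{HolderEqn}, the rest contributes
$$
O(R^2Q^4L^2k\lambda^{2r-2})=O(L^{61}\lambda^{2r}).
$$
Therefore
$$
\sum_m\|f_{r,m}\|^2\leq2\lambda^{2r},\qquad\sum_m\|f_{r,m}\|_*^2\ll L^{61}\lambda^{2r}.
$$
Proposition \ref{InflProp} and Cauchy--Schwarz now yield
$$
\lambda^{2R}=\sum_m\E\langle f_{R,m},\Gamma_\omega f_{R-1,m}\rangle\ll\left(L^{-6}\log^2H+Q^2k^{-j/2}L^{61}\right)\lambda^{2R-1}.
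$$
Since $Q^2k^{-j/2}L^{61}\ll L^{-15}$, we get $\lambda\ll L^{-6}\log^2H$. This contradicts $\lambda>L^{-5}$.
\end{proof}

For an integer $u$, put $\omega(u)=un^{-1}\bmod P$. Although $P$ is far larger than $X$, the moment bound carries over to an interval of values of $u$.

\begin{cor}\label{MomentCor}
We have $\|\Gamma_{\omega(u)}\|\leq2L^{-5}$ for all but $O(4^{-R}XY)$ of the integers $|u|\leq2XY$.
\end{cor}
\begin{proof}
Expanding the trace writes $\tr\Gamma_\omega^{2R}$ as a combination of at most $Y^{4R}$ indicators, with coefficients bounded by $1$. Each is the indicator of an event
$$
(\omega+\ell_i,P)=s_i\qquad(1\leq i\leq2R).
$$
If non-empty, such an event fixes some coordinates of $\omega$ and forbids at most $2R$ values in each other coordinate.

Let $m=\lfloor L^{1/2}\rfloor$. The indicator lies between the truncations of its inclusion--exclusion expansion at orders $m-1$ and $m$. Their means over $\Omega$ differ by at most $(2R)^m/m!\leq e^{-m}$. Each truncation is a signed sum of at most $(2RH+1)^m=X^{o(1)}$ indicators of residue classes. The densities of a residue class in $\Omega$ and among the $\omega(u)$ differ by $O(1/X)$.

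Thus the average of $\tr\Gamma_{\omega(u)}^{2R}$ is at most $L^{-10R}+O(Y^{4R}e^{-m})\leq2L^{-10R}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{MinorProp}}

\begin{proof}
For an integer $u$ with $s=(u,P)\in\mc S$, put $\varphi(u)=g^\flat(u/(Bs))$. Otherwise put $\varphi(u)=0$. Then $\varphi$ is supported in $[1,XY]$, and Equation \eqref{normEqn} gives
$$
\|\varphi\|^2=|\mc S|\,\|g^\flat\|^2\leq k^{-j}|\mc D|H^{j+1}\|g^\flat\|^2\ll k^{-j}|\mc D|XHL^2.
$$
Let $\varphi_u$ be the vector $(\varphi(u+n\ell))_{1\leq\ell\leq Y}$. We estimate
$$
\Sigma=\frac1Y\sum_{u\in\Z}\langle\varphi_u,\Gamma_{\omega(u)}\varphi_u\rangle
$$
in two ways.

Only $|u|\leq2XY$ contribute. Use Corollary \ref{MomentCor} for most $u$, and Equation \eqref{trivEqn} for the rest. Since $\log Y=o(R)$, we get
\begin{equation}\label{upperEqn}
\Sigma\ll L^{-5}\|\varphi\|^2+4^{-R}XYHL^2\ll k^{-j}|\mc D|XHL^{-3}.
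\end{equation}

On the other hand, $(u+n\ell,P)=(\omega(u)+\ell,P)$. So $\Sigma$ is a sum over pairs of integers $(dcv,dc'v')$, where $v=Baw$, $v'=Bbw'$ and $c'v'-cv=tn$ with $0<|t|<H$. Such a pair contributes
$$
k^{-j}\nu(h)G^\flat(v)G^\flat(v')\left(1-\frac{|t|d}Y\right)
$$
provided that $dac$ and $dbc'$ lie in $\mc S$. The condition $(ac,bc')=1$ is automatic, since a common prime would divide $tn$.

We have $|t|d/Y\leq H^{-2}$. By the row sum bound in Equation \eqref{trivEqn}, omitting the last factor costs $O(\|\varphi\|^2/H)$. By Lemma \ref{GoodLem}, each $(c,v,c',v')$ occurs with $|\mc D|(1+O(H^{-1/2}))$ values of $d$.

To sum this last error, fix $h$ and $cv$. Then $c'$ divides $cv+(h-c)n=c'(v'-n)$, which is non-zero and $O(XH)$. This leaves $O(L)$ choices of $(c',v')$, and the same is true with the roles reversed. So the terms of $C^*(h)$ have absolute values summing to $O(L\|G_1\|^2)=O(XHL^3)$. Hence
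$$
\Sigma=k^{-j}|\mc D|\left(\sum_h\nu(h)C^*(h)+O(XH^{1/2}Q^2L^3)\right).
$$
Comparing this with Equation \eqref{upperEqn} proves the proposition.
\end{proof}

\subsection{Putting it Together}

\begin{proof}[Proof of Theorem \ref{VarThm}]
Expand the square, and write $v=n-c'm$ and $v'=n-cm$. For $c\neq c'$, these are exactly the solutions of $c'(v'-n)=c(v-n)$. So the terms with $c\neq c'$ sum to $C^*(0)$. The terms with $c=c'$ sum to $O(L\|G^\flat\|^2)=O(XL^3)$, because $n-v$ has $O(L)$ prime factors. Finally,
$$
C^*(0)=\sum_h\kappa(h)C^*(h)+\sum_h\nu(h)C^*(h),
$$
and Propositions \ref{MajorProp} and \ref{MinorProp} bound the two sums.
\end{proof}

\section{Proof of Theorem \ref{ChebThm}}\label{ChebSec}

Define
$$
\mc N=\sum_{p\in\mc Q_1}\sum_cG(n-Acp)\log p,
$$
and define $\mc N^\sharp$ and $\mc N^\flat$ in the same way from $G^\sharp$ and $G^\flat$.

\subsection{Dealing with $\mc N^\sharp$}

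\begin{prop}\label{SharpProp}
We have $\mc N^\sharp\gg X(\log H)^{-j-1}$.
\end{prop}
\begin{proof}
Fix $a$ and $c$, and put $w=(n-Acp)/(Ba)$. The condition $W<w\leq2W$ confines $p$ to an interval $I$ whose length and endpoints are $\asymp X/H$. The condition that $w$ is an integer congruent to $r_2$ modulo $M$ reads
$$
Acp\equiv n-Bar_2\pmod{BMa}.
$$
Modulo $a$ this places $p$ in one reduced class, since $(a,Acn)=1$. Modulo $BM$, write $p=r_1+Mp'$. We have $a\equiv c\equiv1\pmod M$, so $M$ divides $n-Bar_2-Acr_1$. As $(Ac,B)=1$, the congruence determines $p'$ modulo $B$. Altogether, $p$ is confined to one reduced class modulo $BMa$, lying over $r_1$.

It remains to make $w$ coprime to $n\Pi$. It is automatically coprime to $M$ and to $c$. Any other prime dividing both $n$ and $w$ must equal $p$, and this excludes $O(L)$ values of $p$. So we need only sift by the primes $\varpi\leq2H$ with $\varpi\nmid Mcn$, all of which are odd.

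Let $m\leq X^{1/100}$ be a squarefree product of such primes. The condition $m|w$ confines $p$ to one reduced class modulo $BMam$. By Equation \eqref{APEqn}, the sum of $\log p$ over these $p\in\mc Q_1\cap I$ is
$$
\frac{\delta_1\phi(M)|I|}{\phi(BMam)}+O(X^{49/50}L^2).
$$
The sieve density at $\varpi$ is $1/\varpi$ or $1/(\varpi-1)$. By the fundamental lemma, the sifted sum is $\gg X/(Ha\log H)$.

For the surviving $p$ we have $g^\sharp(w)\gg\log H$. Hence
$$
\mc N^\sharp\gg\sum_{a,c}\frac X{Ha}\gg X(\log H)^{-j-1}.\qedhere
$$
\end{proof}

\subsection{Putting it Together}

\begin{proof}[Proof of Theorem \ref{ChebThm}]
Only primes $p\asymp X/H$ contribute to $\mc N^\flat$. By Cauchy--Schwarz and Theorem \ref{VarThm},
$$
\mc N^\flat\ll(XL/H)^{1/2}(XHL^{-3})^{1/2}=X/L.
$$
Proposition \ref{SharpProp} therefore gives $\mc N\gg X(\log H)^{-j-1}=XL^{-o(1)}$. Each non-zero term of $\mc N$ is $O(L^2)$ and gives a different solution $m_1=cp$, $m_2=aw$. So there are at least $XL^{-5/2}$ solutions. If $A>0$ then $X=n$, and if $A<0$ we let $X\to\infty$.
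\end{proof}

\begin{proof}[Proof of Corollary \ref{IPCor}]
Take $M=\operatorname{lcm}(2,f)$, $E=\Q(\zeta_M)$ and $B=\pm1$. If $n$ is even, take $A=1$. If $n$ is odd, then $f$ is odd and $2\in\mc H$, and we take $A=2$. Choose odd $r_1,r_2$ with $Ar_1\equiv\alpha$ and $r_2\equiv\beta\pmod f$. Theorem \ref{ChebThm} applies, and all the primes occurring in its solutions split completely in $K$.
\end{proof}

\section{Proof of Theorem \ref{mainThm}}\label{mainSec}

Regard $F_i$ as the function $c_iN_{K_i/\Q}$ on a lattice $\Lambda_i\subset K_i$. Let $S$ be a finite set of primes containing $2$. We take it large enough that for $p\notin S$ the fields $K_i$ are unramified at $p$, the $c_i$ are units at $p$, and $\Lambda_i\otimes\Z_p=\mc O_{K_i}\otimes\Z_p$.

\begin{prop}\label{ApproxProp}
For $p\in S$ and $i=1,2$, let $\xi_{i,p}\in\Lambda_i\otimes\Z_p$ satisfy $F_i(\xi_{i,p})\neq0$. Put $n_p=\Phi(\xi_{1,p},\xi_{2,p})$, and fix neighborhoods of the $\xi_{i,p}$. Let $n$ be a non-zero integer sufficiently close to $n_p$ for each $p\in S$.

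If $\Phi$ is indefinite, then $\Phi=n$ has infinitely many integer solutions in these neighborhoods. If $\Phi\geq0$ and $n$ is large and positive, then it has at least $n(\log n)^{-3}$.
\end{prop}
\begin{proof}
Let $M_0$ be a power of $\prod_{p\in S}p$, so large that multiplication by elements congruent to $1$ modulo $M_0$ keeps all points near $\xi_{i,p}$ inside the lattice and the given neighborhood. Let $E_0$ be the Galois closure over $\Q$ of the compositum of the narrow ray class fields of $K_1$ and $K_2$ modulo $M_0$. It is unramified at the primes outside $S$. Its maximal abelian subextension therefore lies in some $\Q(\zeta_M)$, where the prime factors of $M$ are exactly those of $S$. Then $E=E_0(\zeta_M)$ has maximal abelian subextension $\Q(\zeta_M)$.

By weak approximation and the existence of degree one primes in ray classes, there are $\xi_i\in K_i^*$ with the following properties.
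\begin{itemize}
\item They are as close as we like to $\xi_{i,p}$ for $p\in S$.
\item Away from $S$, the ideal $(\xi_i)$ is a prime $\mf q_i$ of prime norm $r_i$.
\item If $\Phi$ is indefinite, then $F_1(\xi_1)$ and $F_2(\xi_2)$ have opposite signs.
\end{itemize}
Thus $\xi_i\in\Lambda_i$ and $F_i(\xi_i)=A_ir_i$, where $A_i$ is an integer with all prime factors in $S$. The number $D=(A_1,A_2)$ is determined by the valuations of the $F_i(\xi_{i,p})$. So if the $\xi_i$ and $n$ are close enough to the local data, then
$$
n\equiv A_1r_1+A_2r_2\pmod{DM}.
$$

Let $\mc Q_i$ be the Chebotarev set for $E$ containing the prime $r_i$. Apply Theorem \ref{ChebThm} to $A_1/D$, $A_2/D$ and $n/D$. It gives solutions of $A_1m_1+A_2m_2=n$ with $m_i\in\mc M_i$, in the required number.

Let $\sigma\in\Gal(E/K_i)$ be the Frobenius of a prime of $E$ above $\mf q_i$. Every $p\in\mc Q_i$ lies under a prime of $E$ with Frobenius $\sigma$. Hence $p$ is the norm of a prime of $K_i$ in the narrow ray class of $\mf q_i$ modulo $M_0$. Similarly, a prime that splits completely in $E$ is the norm of a prime in the trivial class.

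Therefore $m_i$ is the norm of an integral ideal $\gamma_i\mf q_i$, where $\gamma_i$ is totally positive and congruent to $1$ modulo $M_0$. The element $\gamma_i\xi_i$ lies in $\Lambda_i$ and in the given neighborhoods, and $F_i(\gamma_i\xi_i)=A_im_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Near a non-singular point, the $p$-adic solutions of $\Phi=n_p$ form a manifold of codimension one. Those with $F_1F_2=0$ lie on a variety of codimension two. So any non-singular solution can be moved slightly to one with $F_1F_2\neq0$.

In (a), every solution is non-singular by Euler's identity, because $n\neq0$. We apply Proposition \ref{ApproxProp} with $n_p=n$ and with $S$ arbitrarily large.

In (b), suppose that there is a sequence of counterexamples $n\to\infty$. Fix $S$. After passing to a subsequence, the given local solutions converge for each $p\in S$, and so $n$ converges to some $n_p$. The limits are non-singular by the hypothesis on $\Delta$. We move them so that $F_1F_2\neq0$. Proposition \ref{ApproxProp} then applies to all large terms of the subsequence, which is a contradiction.
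\end{proof}

\section{Application}\label{appSec}

We finish with an integral version of the theorem of Heath-Brown and Skorobogatov. It answers Question 1.3 of \cite{DW} over $\Q$ for quadratic polynomials in one variable with distinct rational roots.

\begin{thm}
Let $K$ be a number field, let $c\in\Q^*$, and let $e_1\neq e_2$ be rational. Suppose that $c>0$ or that $K$ has a real place. Let $V$ be the affine variety
$$
N_{K/\Q}(z)=c(t-e_1)(t-e_2).
$$
If an adelic point of $V$ is orthogonal to $\operatorname{Br}(V)$, then its finite part is a limit of points of $V(\Q)$ in the adelic topology. In particular, the Brauer--Manin obstruction is the only obstruction to the existence of integer points on any integral model of $V$.
\end{thm}
\begin{proof}
Let $(t_v,z_v)$ be the adelic point, and let $K^a$ be the maximal abelian subextension of $K/\Q$. For each character $\chi$ of $\Gal(K^a/\Q)$, the cyclic algebras $(t-e_1,\chi)$ and $(c(t-e_2),\chi^{-1})$ agree where both are defined. They therefore give a class in the Brauer group of the smooth variety $V$.

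For large $p$ these classes vanish at every $\Z_p$-point, since one of $t-e_1$ and $c(t-e_2)$ is a unit. Also, every unit of $\Z_p$ is then the norm of a unit. So we may move the adelic point slightly, keeping it orthogonal to these classes, until $(t_v-e_1)$, $(t_v-e_2)$ and $(z_v)$ are ideles.

Orthogonality says that $(t_v-e_1)$ has trivial Artin symbol in $K^a$. By the norm limitation theorem, $t_v-e_1=\alpha N(x_v)$ for some $\alpha\in\Q^*$ and some idele $(x_v)$ of $K$. With $y_v=z_v/x_v$, we obtain an adelic point on
$$
\alpha N(x)-(c\alpha)^{-1}N(y)=e_2-e_1.
$$
The left side is indefinite, by our hypothesis on $c$ and $K$. Choose lattices in $K$ for which all the $x_p$ and $y_p$ are integral, and clear denominators. Theorem \ref{mainThm}(a) gives rational solutions $(x,y)$ approximating the finite part of this point. The points $(t,z)=(e_1+\alpha N(x),xy)$ of $V$ are the required approximations.
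\end{proof}

\end{document}
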